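\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[letterpaper,hmargin=1.1in,vmargin=1.0in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Rist}{Rist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P^1}
\newcommand{\ab}{\mathrm{ab}}
\title{Branching and Finite Constant Fields for\\Postcritically Finite Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the generic preimage tower of a postcritically finite rational map over a number field has a finite constant extension exactly when its closed geometric action is branch. For maps with hyperbolic orbifold, an infinite constant extension contains a cyclotomic $\Z_\ell$-extension, and the abelianization of one explicit open subgroup determines which case occurs. We show that the iterated monodromy group of every such map is weakly branch and has only virtually nilpotent proper quotients. If no critical point is periodic, it is branch and just infinite. We also give a map of degree eighteen whose closed action is branch and whose discrete action is not. These results prove two conjectures of Peng and disprove the third.
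\end{abstract}

\section{The tree action and its constant field}

Fix a number field $K\subset\C$ and a postcritically finite (PCF) map $f\in K(z)$ of degree $d\geq2$, with postcritical set $P$ and iterates $f^n$. Let $E_n$ be generated over $K(t)$ by the solutions of $f^n(z)=t$. Put $C_n=E_n\cap\overline K$ and $C_\infty=\bigcup_nC_n$. Choose a point $t_0$ of $U=\Pp(\C)\setminus P$. The group $\pi=\pi_1(U,t_0)$ acts on the tree $T$ with levels $L_n=f^{-n}(t_0)$. Its image is $\Gamma=\IMG(f)$, the closure of $\Gamma$ is $G$, and the action on $L_n$ is $G_n\simeq\Gal(E_n/C_n(t))$. Following Peng \cite{peng}, set
\begin{equation}\label{eq:index}
 I_n=\frac{|G_1||G_n|^d}{|G_{n+1}|},\qquad b_n=|G_n^{\ab}|.
\end{equation}
The section indices $I_n$ are bounded exactly when $G$ is branch \cite[Proposition 1.1]{peng}.

Fari\~na-Asategui proved that $C_\infty/K$ is finite when $G$ is branch \cite[Theorem 2]{farina}. Peng proved that it is infinite when $b_n$ is unbounded, and that non-Latt\`es quadratic maps without periodic critical points have branch actions \cite[Theorems 1.2 and 3.1]{peng}. He conjectured the converse of Fari\~na-Asategui's theorem. The open case was the \emph{mixed regime}, in which $b_n$ is bounded and $I_n$ is not. Other results on branching and constants concern quadratic, unicritical and cubic polynomials \cite{barth-nek,pink,radi-ji,adams-hyde,hlw}, sufficient conditions for roots of unity \cite{hamblen-jones}, and polynomials whose finite critical points all wander \cite{wandering}. Our arguments apply in every degree and use no explicit recursion.

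For $p\in P$ let $s_p\in\pi$ be a meridian at $p$, and define
\[
 \nu(p)=\lcm\{\deg_xf^n: f^n(x)=p\},\qquad
 \nu_*(p)=\gcd\{\deg_xf^n: f^n(x)=p,\ x\notin P\}.
\]
Here $n$ ranges over the positive integers, and the gcd of the empty set is $\infty$. The orbifold of $f$ is hyperbolic when $\sum_p(1-1/\nu(p))>2$. This fails exactly for the conjugates of power maps, signed Chebyshev maps and Latt\`es maps \cite{dh}. Let $\pi_*$ be the normal closure in $\pi$ of the elements $s_p^{\nu_*(p)}$ with $\nu_*(p)$ finite. Let $\Gamma_*$ be its image in $\Gamma$, and $G_*$ the closure of that image.

\begin{theorem}\label{thm:main}
For every PCF map over a number field, $[C_\infty:K]<\infty$ if and only if $I_n$ is bounded. If the orbifold is hyperbolic, then $G_*$ is open and the following are equivalent.
\begin{enumerate}
\item[(a)] $G$ is branch.
\item[(b)] $C_\infty/K$ is finite.
\item[(c)] There is no prime $\ell$ for which $C_\infty$ contains the cyclotomic $\Z_\ell$-extension of $K$.
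\item[(d)] $G_*^{\ab}$ is finite.
\item[(e)] Every open subgroup of $G$ has finite abelianization.
\item[(f)] $G$ is just infinite.
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{sec:const}. It rests on Theorem~\ref{thm:struct}, which says that $\Gamma$ and $G$ are weakly branch with virtually nilpotent proper quotients whenever the orbifold is hyperbolic. Theorem~\ref{thm:crit} extends Peng's quadratic criterion to all degrees, and Theorem~\ref{thm:counter} separates discrete from closed branching.

\subsection{Sections and peripheral elements}

Connecting paths identify the subtree at each vertex $v$ with $T$ \cite{nek-book}. We write $vw$ for the descendant of $v$ corresponding to $w$. For $\Lambda\in\{\pi,\Gamma,G\}$ the section map $\phi_v:\St_\Lambda(v)\to\Lambda$ is surjective. Denote its kernel by $R_v^\Lambda$, and put $N|_v=\phi_v(\St_N(v))$ for $N\leq\Lambda$. Since $\phi_{vw}=\phi_w\phi_v$,
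\begin{equation}\label{eq:kernels}
 R_v^\Lambda\subseteq R_{vw}^\Lambda,\qquad \phi_v(R_{vw}^\Lambda)=R_w^\Lambda .
\end{equation}
If $N$ is normal in $\Lambda$, then $N|_v$ is normal and depends only on the level of $v$.

Call an element \emph{peripheral} if it is conjugate to a positive power of some $s_p$. For $v\in L_n$ we have $\St_\pi(v)=\pi_1(f^{-n}(U),v)$, and $\phi_v$ is induced by the inclusion $f^{-n}(U)\subseteq U$. Thus $R_v^\pi$ is generated by loops around the points $x\in f^{-n}(P)\setminus P$. Such a loop is peripheral: it is conjugate to $s_p^e$ with $p=f^n(x)$ and $e=\deg_xf^n$. The image of $R_v^\pi$ lies in $R_v^\Gamma$, the group of elements fixing the subtree at $v$ pointwise.

The rigid stabilizer $\Rist_\Lambda(v)$, for $\Lambda=\Gamma$ or $G$, consists of the elements that move only descendants of $v$. Their product over $L_n$ is $\Rist_\Lambda(n)$. The action is \emph{weakly branch} if all $\Rist_\Lambda(n)$ are nontrivial, and \emph{branch} if they have finite index. An infinite group is \emph{just infinite} if its proper quotients are finite. We write $\gamma_i$ for the lower central series.

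Subgroups of $G$, including commutator subgroups, are always taken closed. For a finite-index subgroup $V$ of $\Gamma$ or $G$, let $\widetilde V$ be its preimage in $\pi$ and $X_V\to\Pp$ the corresponding compact branched cover.

\subsection{The spherical cover}

The weights $\nu_*$ are close to the maximal orbifold in Pakovich's theory of generalized Latt\`es maps \cite{pakovich}. Under a transitivity hypothesis on level stabilizers, Radi showed that their deep sections contain a normal subgroup whose quotient is a finite von Dyck group \cite{radi-mixing}. The next lemma and Proposition~\ref{prop:sections} give a version of this phenomenon for all nontrivial normal subgroups.

\begin{lemma}\label{lem:star}
Suppose the orbifold is hyperbolic. Then $\sum_p(1-1/\nu_*(p))<2$, the group $\pi_*$ has finite index, and its compact cover $X_*$ has genus zero. For all large $n$, the groups $R_v^\pi$ with $v\in L_n$ generate $\pi_*$. Moreover $\pi_*|_v\supseteq\pi_*$ for every vertex $v$.
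\end{lemma}
\begin{proof}
The ratios $|f^{-n}(p)|/d^n$ decrease to a limit $c(p)$, and Riemann--Hurwitz gives $\sum_p(1-c(p))=2$. Since $|f^{-n}(p)|\leq|P|+d^n/\nu_*(p)$, we have $c(p)\leq1/\nu_*(p)$. Hence $\sum_p(1-1/\nu_*(p))\leq2$.

Suppose equality holds, so that $c(p)=1/\nu_*(p)$ for every $p$. Let $x\in f^{-m}(p)\setminus P$ and $e=\deg_xf^m$. The point $x$ has $d^{n-m}$ preimages under $f^{n-m}$, and $f^n$ has degree $e$ at each of them. Therefore
\[
 c(p)\leq d^{-m}+(1-ed^{-m})/\nu_*(p),
\]
which forces $e=\nu_*(p)$. If $\nu_*(p)$ is finite, then $p$ is not an exceptional point of $f$, since the exceptional set is completely invariant and lies in $P$. Each iterated preimage of $p$ then has a further preimage outside $P$. It follows that $\nu(p)=\nu_*(p)$ whenever the latter is finite. This contradicts hyperbolicity.

The inequality is therefore strict, and the orbifold group $\pi/\pi_*$ is finite. Peripheral elements generate $\pi_*$, so $X_*$ is simply connected. The groups $R_v^\pi$ with $v\in L_n$ generate the normal closure of the powers $s_p^{\deg_xf^n}$ with $x\in f^{-n}(p)\setminus P$. These sets of exponents increase with $n$, so their gcd is eventually $\nu_*(p)$. The last assertion follows from \eqref{eq:kernels}.
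\end{proof}

\section{Normal subgroups and weak branching}\label{sec:normal}

In this section the orbifold is hyperbolic. Let $J$ be the Julia set and $\mu$ the measure of maximal entropy, so that $f^*\mu=d\mu$. We use Levin's theorem \cite{levin} in the form given by Dujardin--Favre--Gauthier \cite[Theorem 2.1 and Corollary 2.4]{dfg}. If $f$ is not conjugate to a power, signed Chebyshev or Latt\`es map, and $\Delta$ is a disc meeting $J$, then only finitely many holomorphic maps $\sigma:\Delta\to\Pp$ satisfy $\sigma^{-1}(J)=J\cap\Delta$ and $\sigma^*\mu=\mu|_\Delta$.

\subsection{Separating rays}

For a ray $\xi\in\partial T$, let $\xi_n$ be its vertex in $L_n$. For $\Sigma\subseteq\partial T$, put $\Sigma_n=\{\xi_n:\xi\in\Sigma\}$.

\begin{lemma}\label{lem:sep}
If $\xi\neq\eta$, then for some $n$ a peripheral element of $R^\pi_{\xi_n}$ moves $\eta_n$.
\end{lemma}
\begin{proof}
Otherwise $R^\pi_{\xi_n}$ fixes $\eta_n$ for every $n$. Consider the germ at $\xi_n$ of the solution of $f^n\circ\sigma=f^n$ with $\sigma(\xi_n)=\eta_n$. It defines an algebraic function, whose monodromy on $f^{-n}(U)$ is the action of $\St_\pi(\xi_n)$ on the orbit of $\eta_n$. The normal subgroup $R^\pi_{\xi_n}$ fixes this whole orbit. Thus the function is unramified over $U$.

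Fix a disc $\Delta\subset U$ meeting $J$, and choose a branch $\sigma_n:\Delta\to\Pp$ for each $n$. The equation $f^n\circ\sigma_n=f^n$ gives $\sigma_n^{-1}(J)=J\cap\Delta$ and $\sigma_n^*\mu=\mu|_\Delta$. Choose $m$ with $\xi_m\neq\eta_m$. For $n\geq m$ the identity $f^{n-m}\circ\sigma=f^{n-m}$ fails for the original germ, hence for $\sigma_n$. It holds for $\sigma_k$ when $k\leq n-m$. So there are infinitely many distinct $\sigma_n$, contrary to Levin's theorem.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $\Sigma\subseteq\partial T$ be closed and nonempty. Suppose that $R_v^\Gamma$ preserves $\Sigma_n$ for every $n$ and every $v\in\Sigma_n$. Then $\Sigma$ is a single ray or is open.
\end{proposition}
\begin{proof}
Let $W_k$ be the $\Gamma$-orbit of the set $\Sigma_k$. Its cardinality is nondecreasing in $k$. If it is bounded, then $\Sigma$ has an open stabilizer in $G$. An open subgroup has finitely many orbits on $\partial T$, all closed and therefore open. Hence $\Sigma$ is open.

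Suppose instead that $|W_k|\to\infty$ and that $\Sigma$ contains distinct rays $\xi,\eta$. For a finite transitive $\pi$-set $Z$, let $l_p(z)$ be the length of the $s_p$-orbit of $z$. The Euler characteristic of the associated compact cover, divided by its degree, is
\[
 \epsilon(Z)=2-|P|+\sum_{p\in P}\frac1{|Z|}\sum_{z\in Z}\frac1{l_p(z)} .
\]
In particular $\epsilon(W_k)\leq2/|W_k|$. Let $Z_k$ be the orbit of the pair $(\Sigma_k,\eta_k)$. By hypothesis $R^\pi_u$ fixes every pair $(S,u)\in Z_k$. The projection $Z_k\to L_k$ therefore corresponds to a cover of the source sphere of $f^k$ that is unramified over $U$. If its degree is $r$, its Euler characteristic is at least $r(2-|P|)$. Thus $\epsilon(Z_k)\geq(2-|P|)/d^k$, and
\begin{equation}\label{eq:defect}
 \frac1{|Z_k|}\sum_{(S,u)\in Z_k}\ \sum_{p\in P}\Bigl(\frac1{l_p(S)}-\frac1{l_p(S,u)}\Bigr)
 =\epsilon(W_k)-\epsilon(Z_k)\leq\frac2{|W_k|}+\frac{|P|-2}{d^k}.
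\end{equation}
Every term on the left is nonnegative, and the right side tends to zero.

By Lemma~\ref{lem:sep}, some peripheral $g\in R^\pi_{\xi_n}$ moves $\eta_n$. Choose the meridians so that $g=s_p^e$. For $k\geq n$, a proportion $1/|Z_n|$ of the pairs $(S,u)\in Z_k$ project to $(\Sigma_n,\eta_n)$. For such a pair, $S$ contains a descendant of $\xi_n$, so $g$ preserves $S$ by \eqref{eq:kernels} and the hypothesis. But $g$ moves $u$. Hence $l_p(S)\leq e$ and $l_p(S,u)\geq2l_p(S)$. The left side of \eqref{eq:defect} is then at least $1/(2e|Z_n|)$ for all $k\geq n$, a contradiction.
\end{proof}

\subsection{Sections of normal subgroups}

\begin{proposition}\label{prop:sections}
Let $\Lambda$ be $\Gamma$ or $G$, and let $N$ be a nontrivial normal subgroup. Then $N|_v\supseteq\Lambda_*$ for all sufficiently deep vertices $v$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the closure of the $N$-orbit of a ray moved by $N$. Each $\Sigma_n$ is an $N$-orbit, so by normality it is preserved by the stabilizer of any of its vertices. By Proposition~\ref{prop:rigid}, $\Sigma$ contains all rays through some vertex $u$. Thus $M=N|_u$ is normal and level transitive.

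Take $w$ on a level where the kernels generate $\pi_*$, as in Lemma~\ref{lem:star}. The group $MR_w^\Lambda$ is normalized by $M$ and by $\St_\Lambda(w)$, whose product is $\Lambda$. It therefore contains the kernels at all vertices of that level, and so contains $\Lambda_*$. Since $\phi_w$ kills $R_w^\Lambda$,
\[
 N|_{uw}=M|_w=(MR_w^\Lambda)|_w\supseteq\Lambda_*|_w\supseteq\Lambda_* .
\]
The last inclusion also carries the conclusion to all deeper levels.
\end{proof}

The commutator step in the next proof is standard for subdirect products \cite{bridson-miller}. The use of minimal supports is in the spirit of Wilson's analysis of just infinite groups \cite{wilson}.

\begin{theorem}\label{thm:struct}
If the orbifold is hyperbolic, then $\Gamma$ and $G$ are weakly branch, and all their proper quotients are virtually nilpotent.
\end{theorem}
\begin{proof}
Let $N\neq1$ be normal in $\Lambda\in\{\Gamma,G\}$, and choose a level $n$ as in Proposition~\ref{prop:sections}. Put $N'=N\cap\St_\Lambda(n)$ and $R'_v=R^\Lambda_v\cap\St_\Lambda(n)$ for $v\in L_n$. Each $\phi_v(N')$ has finite index in $\Lambda$, so $V=\bigcap_vN'R'_v$ has finite index. The $R'_v$ are normal in $\St_\Lambda(n)$. An iterated commutator with one entry from each of them therefore lies in $\bigcap_vR'_v=1$. Hence $\gamma_{d^n}(V)\subseteq N$, and $\Lambda/N$ is virtually nilpotent.

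It remains to prove that $\Gamma$ is weakly branch. We first show that it is not virtually abelian. If it were, comparison of ranks would make the kernel $R_v^\Gamma$ of each surjection $\phi_v$ finite. The kernels on one level would form a finite conjugation-invariant set of torsion elements. Such a set generates a finite group by Dietzmann's lemma. This is impossible, since on a deep level they generate a group containing $\Gamma_*$. Proposition~\ref{prop:sections} now gives:
\begin{itemize}
\item[(A)] Two nontrivial normal subgroups of $\Gamma$ never commute.
\end{itemize}
Indeed, their deep sections would commute, making $\Gamma_*$ abelian. We deduce:
\begin{itemize}
\item[(B)] A nontrivial subgroup $M$ whose normalizer has finite index is infinite and nonabelian.
\end{itemize}
To see this, let $V$ be a finite-index normal subgroup normalizing $M$. If $M$ is finite or $M\cap V=1$, then some finite-index normal subgroup has nontrivial centralizer, contrary to (A). If $M$ is abelian and $M\cap V\neq1$, the finitely many conjugates of $M\cap V$ generate a nilpotent normal subgroup, by Fitting's theorem. Its center contradicts (A).

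For $S\subseteq L_n$, let $M_S$ consist of the elements of $\St_\Gamma(n)$ with trivial sections at all vertices of $L_n\setminus S$. It is normal in $\St_\Gamma(n)$. Call $S$ \emph{minimal} if it is minimal subject to $M_S\neq1$. In that case $\phi_v$ is injective on $M_S$ for each $v\in S$. Let $v\in S$ and $g\in R_v^\Gamma$. The groups $M_S$ and $M_{gS}=gM_Sg^{-1}$ have the same image under $\phi_v$. If $gS\neq S$, then $[M_S,M_{gS}]\subseteq M_{S\cap gS}=1$. The common image, and hence $M_S$, would be abelian, contrary to (B). So $gS=S$, and $[g,M_S]\subseteq M_S\cap R_v^\Gamma=1$. Thus $R_v^\Gamma$ preserves $S$ and centralizes $M_S$.

If $S_n\subseteq L_n$ is minimal, then $M_{S_n}$ is infinite by (B), so it meets $\St_\Gamma(n+1)$ nontrivially. We can therefore choose a minimal set $S_{n+1}$ among the children of $S_n$. By minimality of $S_n$, it projects onto $S_n$. Starting from the root, we obtain a closed set $\Sigma$ with $\Sigma_n=S_n$. Proposition~\ref{prop:rigid} applies to it.

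Suppose that $\Sigma$ contains all rays through a vertex $u$. Take $n$ as in Lemma~\ref{lem:star}, and let $S$ be the chosen minimal set $n$ levels below $u$. For each $w\in L_n$ we have $uw\in S$, so $R^\Gamma_{uw}$ centralizes $M_S$. Applying $\phi_u$ shows that $R_w^\Gamma$ centralizes $\phi_u(M_S)\neq1$. Then $\Gamma_*$ has nontrivial centralizer, contrary to (A). Hence $\Sigma$ is a single ray $\xi$, and $\Rist_\Gamma(\xi_n)=M_{S_n}\neq1$ for every $n$.
\end{proof}

\begin{corollary}\label{cor:ji}
Let $\Lambda$ be $\Gamma$ or $G$. If every finite-index subgroup has finite abelianization, then $\Lambda$ is just infinite. If $\Lambda$ is just infinite, then it is branch.
\end{corollary}
\begin{proof}
A finitely generated nilpotent group, discrete or profinite, is finite when its abelianization is finite. This gives the first claim. The second holds because $\Rist_\Lambda(n)$ is a nontrivial normal subgroup.
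\end{proof}

\begin{corollary}
We have $\log I_n=O(n)$ and $\log|G_n|=\delta d^n+O(n)$ with $\delta>0$. In particular $G$ has positive Hausdorff dimension in $\operatorname{Aut}T$.
\end{corollary}
\begin{proof}
For $v\in L_1$ the group $D=\phi_v(\Rist_G(v))$ is nontrivial and normal. Its elements can be placed independently at all vertices of $L_1$. If $D_n$ is its image in $G_n$, this gives $I_n\leq[G_n:D_n]^d$. The group $G_n/D_n$ has exponent dividing $(d!)^n$ and is a quotient of the finitely generated virtually nilpotent group $G/D$. So $\log I_n=O(n)$, and \eqref{eq:index} gives the expansion with $\delta\geq0$.

For $v\in L_m$, Proposition~\ref{prop:sections} shows that $\phi_v(\Rist_G(v))$ has an orbit of size at least $c_md^n$ on $L_n$, with $c_m>0$. Thus $|G_{n+m}|\geq(c_md^n)^{d^m}$. Since $m$ is arbitrary, $n^{-1}\log|G_n|\to\infty$, which excludes $\delta=0$.
\end{proof}

\section{A branching criterion in every degree}

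The orbifold remains hyperbolic until Theorem~\ref{thm:crit}. By a \emph{character} of a profinite group we mean a continuous homomorphism to the additive group $\Q_\ell$, for some prime $\ell$. An open subgroup of $G$ is topologically finitely generated, and its order involves only primes at most $d$. Its abelianization is therefore finite exactly when all its characters vanish.

\begin{lemma}\label{lem:reduce}
Let $V$ be normal of finite index in $\Lambda\in\{\Gamma,G\}$. There are integers $n,c\geq1$ and a finite-index normal subgroup $B$ of $\Lambda$ with the following properties. Put
\[
 V'=\{g\in V\cap\St_\Lambda(n):\phi_v(g)\in B\text{ for all }v\in L_n\}.
\]
\begin{enumerate}
\item[(i)] If $g\in V'$ and $\phi_v(g)\in\gamma_{c+1}(B)$ for all $v\in L_n$, then $g\in[V,V]$.
\item[(ii)] Let $F$ be a field of characteristic zero, and let $\mathcal E$ be a $\pi$-invariant subspace of $\Hom(\widetilde B,F)$. Suppose that $\lambda\in\Hom(\widetilde V,F)$ equals $\sum_{v\in L_n}\lambda_v\circ\phi_v$ on $\widetilde V'$, with $\lambda_v\in\mathcal E$. Then the $\lambda_v\in\mathcal E$ can be chosen $\pi_*$-invariant.
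\end{enumerate}
\end{lemma}
\begin{proof}
Choose $n$ with $V|_v\supseteq\Lambda_*$ for $v\in L_n$. The group $M=\phi_v([V,V]\cap\Rist_\Lambda(v))$ is normal and independent of $v\in L_n$. It is nontrivial, because $V\cap\Rist_\Gamma(v)$ is nonabelian by weak branching and (B). Theorem~\ref{thm:struct} supplies $B$ and $c$ with $\gamma_{c+1}(B)\subseteq M$. An element as in (i) is then a product of elements of the groups $[V,V]\cap\Rist_\Lambda(v)$.

For (ii), regard $(\lambda_v)$ as a homomorphism on $\widetilde B^{L_n}$. The recursion $\pi\to\pi\wr\operatorname{Sym}(L_n)$ makes $\widetilde V$ act on such tuples by conjugation, through the finite group $\widetilde V/\widetilde V'$. Restriction to $\widetilde V'$ is equivariant, and $\lambda$ is invariant. By averaging we may take the tuple to be invariant. Each $\lambda_v$ is then fixed by $\widetilde V|_v$. The action of $\pi$ on $\mathcal E$ factors through $\Lambda/B$, where the image of $\widetilde V|_v$ contains that of $\pi_*$.
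\end{proof}

We also use the theorem of Morgan and Hain \cite{morgan,hain}. For a pointed smooth complex variety $Y$, the rational Malcev Lie algebra $\mathfrak l(Y)$ of $\pi_1(Y)/\gamma_{c+1}$ has a functorial mixed Hodge structure. This structure is compatible with the bracket and induces the usual one on $H_1(Y,\Q)$. For a punctured curve $Y$ with compactification $X$, it follows that $\mathfrak l(Y)/W_{-2}=H_1(X,\Q)$.

\begin{proposition}\label{prop:inertia}
Let $V$ be normal of finite index in $\Gamma$. A homomorphism $\lambda:V\to\Q$ that kills all peripheral elements of $V$ is zero. The same holds for characters of open normal subgroups of $G$.
\end{proposition}
\begin{proof}
Take $n,c,B,V'$ from Lemma~\ref{lem:reduce}, and let $Y'$ and $Y_B$ be the covers of $U$ belonging to $\widetilde V'$ and $\widetilde B$. For $v\in L_n$, the morphism $Y'\to f^{-n}(U)\subseteq U$ lifts to $Y_B$ and induces $\phi_v$. Using the images of a base point of $Y'$ as base points, we obtain a morphism of mixed Hodge structures
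\[
 \theta:\mathfrak l(Y')\longrightarrow\mathfrak n=\bigoplus_{v\in L_n}\mathfrak l(Y_B).
\]
View $\lambda$ as a linear form on $\mathfrak l(Y')$. It kills $\ker\theta$, by Lemma~\ref{lem:reduce}(i) and exactness of the Malcev functor on finitely generated nilpotent groups. It kills $W_{-2}\mathfrak l(Y')$ by hypothesis. Strictness of $\theta$ gives
\[
 \theta^{-1}(W_{-2}\mathfrak n)=W_{-2}\mathfrak l(Y')+\ker\theta .
\]
So $\lambda$ is the pullback of a linear form on $\mathfrak n/W_{-2}=H_1(X_B,\Q)^{L_n}$. That is, $\lambda=\sum_v\lambda_v\circ\phi_v$ on $\widetilde V'$ with $\lambda_v\in H^1(X_B,\Q)$.

By Lemma~\ref{lem:reduce}(ii) we may take the $\lambda_v$ to be $\pi_*$-invariant. They then come from the curve $X_B/\pi_*$, which is a quotient of $X_*$ and so has genus zero. Thus $\lambda$ vanishes on $V'$, and hence on $V$.

For a character of an open normal subgroup $V$ of $G$, restrict to the dense subgroup $V\cap\Gamma$ and compose with $\Q$-linear forms on $\Q_\ell$.
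\end{proof}

\begin{theorem}\label{thm:crit}
Let $f$ be a PCF map of any degree $d\geq2$ with no periodic critical point. Either $f$ is Latt\`es, or both $\Gamma$ and $G$ are branch and just infinite.
\end{theorem}
\begin{proof}
Power and signed Chebyshev maps have periodic critical points, so we may assume that the orbifold is hyperbolic. An orbit meets each critical point at most once. Hence the local degrees of the iterates are bounded, and every peripheral element of $\Gamma$ has finite order. By Proposition~\ref{prop:inertia}, all finite-index normal subgroups of $\Gamma$ and $G$ have finite abelianization. The same then holds for all finite-index subgroups, and Corollary~\ref{cor:ji} applies.
\end{proof}

\section{Finiteness of the constants}\label{sec:const}

Let $\mathcal A$ be the \'etale fundamental group of $\Pp_K\setminus P$ at $t_0$. It acts on $T$ and normalizes $G$. The kernel of this action maps onto $\Gal(\overline K/C_\infty)$. The inclusions $f^{-n}(U)\subseteq U$ are defined over $K$, so the section maps extend to $\phi_v:\St_{\mathcal A}(v)\to\mathcal A$ and preserve the $\ell$-adic cyclotomic character $\chi_\ell$.

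Suppose the orbifold is hyperbolic, and let $V$ be open and normal in $G$. Choose a model of the cover $X_V$ over a number field over which the points above $P$ are rational. It defines an open subgroup $\mathcal A_V\leq\mathcal A$ normalizing $V$. By the branch-cycle lemma \cite{fried}, used in the same way in \cite[Theorem 1.2]{peng}, an element of $\mathcal A_V$ conjugates each peripheral element of $V$ to a $V$-conjugate of its cyclotomic power. Proposition~\ref{prop:inertia} therefore gives
\begin{equation}\label{eq:cycl}
 \lambda(\tau g\tau^{-1})=\chi_\ell(\tau)\lambda(g)\qquad(\tau\in\mathcal A_V,\ g\in V)
\end{equation}
for every character $\lambda:V\to\Q_\ell$.

\begin{proposition}\label{prop:descent}
If the orbifold is hyperbolic and $G_*^{\ab}$ is finite, then every open subgroup of $G$ has finite abelianization.
\end{proposition}
\begin{proof}
It suffices to show that a character $\lambda:V\to\Q_\ell$ of an open normal subgroup vanishes. Take $n,c,B,V'$ from Lemma~\ref{lem:reduce}. Put $\mathcal N=(B/\gamma_{c+1}B)^{L_n}$, and let $\mathcal H\leq\mathcal N$ be the image of $V'$ under the section maps. By part (i) of that lemma, $\lambda$ induces a character of $\mathcal H$.

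The elements of $\mathcal A_{V'}$ that fix $L_n$ and have all their level-$n$ sections in $\mathcal A_B$ form an open subgroup. Since $K$ is a number field, this subgroup contains an element $\tau$ for which $q=\chi_\ell(\tau)$ is not a root of unity. Conjugation by $(\phi_v(\tau))_v$ is an automorphism of $\mathcal N$ preserving $\mathcal H$. By \eqref{eq:cycl}, it multiplies $\lambda$ and all $\Q_\ell$-valued characters of $\mathcal N$ by $q$. By multilinearity of commutators, it multiplies the $\Q_\ell$-valued characters of $\gamma_i\mathcal N/\gamma_{i+1}\mathcal N$ by $q^i$.

Characters extend from closed subgroups of finitely generated abelian profinite groups. Suppose $i\geq2$ and $\lambda$ kills $\mathcal H\cap\gamma_{i+1}\mathcal N$. Its restriction to $\mathcal H\cap\gamma_i\mathcal N$ then extends to $\gamma_i\mathcal N/\gamma_{i+1}\mathcal N$. This restriction is multiplied both by $q$ and by $q^i$, so it vanishes. By descending induction, $\lambda$ kills $\mathcal H\cap[\mathcal N,\mathcal N]$. It therefore extends to $\mathcal N$, and $\lambda=\sum_v\lambda_v\circ\phi_v$ on $V'$ for characters $\lambda_v$ of $B$.

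By Lemma~\ref{lem:reduce}(ii) we may take the $\lambda_v$ to be $G_*$-invariant. An invariant character of the open normal subgroup $B\cap G_*$ of $G_*$ extends to $G_*$ by the transfer, and so is zero. Hence every $\lambda_v$ vanishes, and so does $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that the orbifold is hyperbolic. Lemma~\ref{lem:star} shows that $G_*$ is open. The implication (a)$\Rightarrow$(b) is \cite[Theorem 2]{farina}, and (b)$\Rightarrow$(c) is clear.

If (d) fails, then $G_*$ has a nonzero character with values in some $\Q_\ell$. By \eqref{eq:cycl}, $\chi_\ell$ is trivial on the elements of $\mathcal A_{G_*}$ that act trivially on $T$. Thus $\chi_\ell(\Gal(\overline K/C_\infty))$ is finite and lies in the torsion subgroup of $\Z_\ell^\times$. This says that $C_\infty$ contains the cyclotomic $\Z_\ell$-extension of $K$, and proves (c)$\Rightarrow$(d). Proposition~\ref{prop:descent} gives (d)$\Rightarrow$(e), and Corollary~\ref{cor:ji} gives (e)$\Rightarrow$(f)$\Rightarrow$(a).

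For the remaining orbifolds, $C_\infty/K$ is infinite. A power map has $b_n=d^n$, so \cite[Theorem 1.2]{peng} applies. For signed Chebyshev and Latt\`es maps, $FC_\infty$ contains an infinite abelian extension of some number field $F$ by \cite[Proposition 4.1]{peng}. In these cases $G$ is not branch, by \cite[Theorem 2]{farina}, so $I_n$ is unbounded.
\end{proof}

The critical portrait often suffices to verify condition (d). Call $p\in P$ an \emph{$\ell$-point} if it lies on a cycle containing a critical point whose local degree is divisible by $\ell$.

\begin{corollary}\label{cor:portrait}
Suppose the orbifold is hyperbolic and, for each prime $\ell$, at most one point of $X_*$ lies above an $\ell$-point. Then $G$ is branch and $C_\infty/K$ is finite. This applies to every PCF polynomial with hyperbolic orbifold and no finite periodic critical point.
\end{corollary}
\begin{proof}
If $p$ is not an $\ell$-point, the degrees $\deg_xf^n$ over $p$ have bounded $\ell$-part. So do the orders of $s_p$ in the groups $G_n$. A character $G_*\to\Q_\ell$ therefore kills the peripheral elements above $p$. Since $X_*$ is a sphere, $\pi_*$ is generated by loops around all its punctures but one. Thus the character vanishes, and (d) holds.

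For a polynomial, $\nu_*(\infty)=\infty$. By Lemma~\ref{lem:star}, at most one other point has $\nu_*>1$. Hence $s_\infty$ generates $\pi/\pi_*$, and only one point of $X_*$ lies above $\infty$.
\end{proof}

\section{The three conjectures and two examples}

The first assertion of Theorem~\ref{thm:main} is Conjecture~3 of \cite{peng}. Conjecture~2 there asks, in the mixed regime, for an infinite abelian subextension of the constants after a finite base change. Peng proved this for signed Chebyshev and Latt\`es maps, and power maps are not mixed. In all other cases Theorem~\ref{thm:main} gives a cyclotomic $\Z_\ell$-extension with no base change.

The theorem also characterizes the mixed regime for hyperbolic orbifolds: $G^{\ab}$ is finite and $G_*^{\ab}$ is infinite. In particular the cover $X_*\to\Pp$ must be nontrivial. For Peng's example $(-3z^2+4z-1)/(4z-1)$, the weight $\nu_*$ equals two at $1,1/4,\infty$ and one at $0$, so this cover has Klein four group.

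Conjecture~1 of \cite{peng} says that $\Gamma$ is branch whenever $G$ is. Theorem~\ref{thm:crit} confirms it when no critical point is periodic. In general it fails, because a multiplicative relation among the preimages can constrain the discrete sections while leaving their closure open.

\begin{theorem}\label{thm:counter}
The map
\[
 f(z)=\frac{27z^3(z^3+1)^4}{4(z^6+4z^3+1)^3-27z^3(z^3+1)^4}
\]
is PCF over $\Q$. Its closed action $G$ is branch, and its discrete action $\Gamma$ is not.
\end{theorem}
\begin{proof}
The identity $2(a^2+4a+1)^3-27a(a+1)^4=(a-1)^4(2a+1)(a+2)$, with $a=z^3$, gives the following fibers.
\begin{center}
\small
\begin{tabular}{@{}rll@{}}
\toprule
Value & Preimages & Local degrees\\
\midrule
$0$ & $0,\ \infty,$ and the roots of $z^3+1$ & $3,\ 3,\ 4,4,4$\\
$1$ & the roots of $z^3-1$ and of $(2z^3+1)(z^3+2)$ & $4,4,4,$ and six times $1$\\
$-1$ & the roots of $z^6+4z^3+1$ & six times $3$\\
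\bottomrule
\end{tabular}
\end{center}
Their total ramification is $34=2\cdot18-2$, so there are no other critical values. Thus $P=\{0,1,-1\}$. The points $0$ and $1$ are fixed, with local degrees three and four, and $f(-1)=0$. The weights $\nu$ are $(\infty,\infty,3)$, so the orbifold is hyperbolic. The table gives $\nu_*(0)=\nu_*(1)=1$, and hence $\pi_*=\pi$. The only $3$-point is $0$, the only $2$-point is $1$, and no other prime occurs. By Corollary~\ref{cor:portrait}, $G$ is branch.

Put $h(z)=z/(z-1)$, and let $\lambda:\pi\to\Z$ be the winding number of $h$ about zero along a loop. This homomorphism is onto. We claim that it factors through $\Gamma$. Since $f$ fixes $0$ and $1$, the norm $\prod_{f^n(z)=t}h(z)$ has the same divisor as $h(t)$. Therefore
\[
 \lambda(g)=\sum_{v\in L_n}\lambda(\phi_v(g))\qquad\text{for }g\in\St_\pi(n).
\]
Every critical orbit lands on $0$ or $1$, so $f$ is expanding near $J$ \cite[Theorem 19.1]{milnor}. The lifts of a fixed loop in $U$ thus approach the compact set $J\subset U$, and their diameters tend uniformly to zero. If $g$ acts trivially on $T$, its lifts are closed, and for large $n$ they are all contractible in $U$. So $\lambda(g)=0$, as claimed.

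Let $\omega$ be a primitive cube root of unity. The map $f$ is invariant under $z\mapsto\omega z$ and $z\mapsto1/z$. For $v\in L_1$, the points $v,1/v,\omega v,1/(\omega v)$ are four distinct vertices of $L_1$. From $h(z)/h(1/z)=-z$ we obtain
\[
 h(1/z)\,h(\omega z)=\omega\,h(z)\,h(1/(\omega z)).
\]
Taking winding numbers along the lift at $v$ gives
\[
 \lambda\phi_{1/v}+\lambda\phi_{\omega v}=\lambda\phi_v+\lambda\phi_{1/(\omega v)}\qquad\text{on }\St_\Gamma(1).
\]
Hence $\lambda$ kills $\phi_v(\Rist_\Gamma(v))=\phi_v(\Rist_\Gamma(1))$. This subgroup has infinite index in $\Gamma$, and so does $\Rist_\Gamma(1)$.
\end{proof}

\paragraph{Polynomials.}
Fari\~na-Asategui's Conjecture~3 in \cite{farina} concerns polynomials with hyperbolic orbifold and nontrivial constants. It predicts that branching, finiteness of the constants, and the absence of finite periodic critical points are equivalent. For PCF polynomials over number fields, our results show that the first two conditions are equivalent and follow from the third. They do not imply the third. Take
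\[
 f(z)=15z^7-70z^6+126z^5-105z^4+35z^3,\qquad f'(z)=105z^2(z-1)^4 .
\]
The critical points $0,1,\infty$ are fixed, with local degrees $3,5,7$, and $\nu_*(0)=\nu_*(1)=1$. Corollary~\ref{cor:portrait} makes $C_\infty/\Q$ finite. The discriminant of $f(z)-t$ is $ct^2(t-1)^4$ for some $c\in\Q$. For real $t\neq0,1$ there are three pairs of nonreal roots, so $c<0$. Thus $\sqrt c\in C_1$, and the constant extension is nontrivial.

\paragraph{Remaining questions.}
We have not determined $C_\infty$ when it is infinite. For a hyperbolic orbifold, is it always a finite extension of $K(\mu_{m^\infty})$ for some $m$? We also leave open an exact criterion for discrete branching in the presence of periodic critical points.

\end{document}
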